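\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\eps}{\epsilon}
\newcommand{\St}{\mathrm{St}}
\newcommand{\R}{\mathbb{R}}

\title{An Optimal Transformation from Sparse to Light Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{lightness} of a spanner is its weight divided by the weight of a minimum spanning tree. Le and Solomon showed that a sparse spanner oracle of sparsity $\chi$ yields a $(1+O(\eps))$-spanner of lightness $O((\chi/\eps+1/\eps^2)\log(1/\eps))$. Their work leaves two gaps: (i) it does not decide whether the logarithm is needed, and (ii) for Euclidean Steiner spanners in dimension at least three, it misses the lower bound by a polynomial factor.

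We close both gaps. The optimal lightness for the transformation is
\[\Theta\Big(\Big(\frac{\chi}{\eps}+\frac1{\eps^2}\Big)\log\min\Big\{\chi,\frac1\eps\Big\}\Big).\]
The upper bound rests on two packing lemmas for the greedy spanner, and has the following applications.
\begin{itemize}
\item For graphs of \emph{treewidth} $k\ge4$, the optimal lightness is given by the same formula with $\chi=k$. For \emph{$K_r$-minor-free graphs}, $r\ge6$, it is $\Theta(\eps^{-2}\log r)$ whenever $r\sqrt{\log r}\le1/\eps$. In the remaining range we determine it up to a factor $O(\log\log r)$.
\item For every fixed $d\ge3$, every finite set in $\R^d$ has a \emph{Steiner} $(1+\eps)$-spanner of lightness $O(\eps^{-d/2})$. This improves the bound $\tilde O(\eps^{-(d+1)/2})$ and matches the lower bound of Bhore and T\'oth.
\end{itemize}
\end{abstract}

\section{Introduction}

A spanning subgraph $H$ of an edge-weighted graph $G$ is a \emph{$t$-spanner} if $d_H(x,y)\le t\,d_G(x,y)$ for all vertices $x,y$. Its \emph{sparsity} is its number of edges per vertex, and its \emph{lightness} is $w(H)/w(\mathrm{MST}(G))$. Sparsity is usually the easier of the two to bound. Building on \cite{CW18,BLW17,LS19,Le20}, Le and Solomon~\cite{LS23} gave a general way to convert bounds on sparsity into bounds on lightness. We study three questions that their work leaves open.

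\paragraph{The cost of the transformation.}
The main theorem of \cite{LS23} starts from an oracle that spans the edges of one weight scale, at a cost of $\chi$ edges per cluster. For stretch $1+O(\eps)$ it produces a spanner of lightness $O((\chi/\eps+1/\eps^2)\log(1/\eps))$. The logarithm arises because the scales are split into $\log(1/\eps)$ groups, each of which is charged to the whole MST. For general graphs, Bodwin~\cite{Bod24} gave a direct counting proof that avoids this splitting, but it does not give a transformation.

\begin{question}\label{q1}
What lightness does an oracle of sparsity $\chi$ guarantee? Is the logarithm necessary?
\end{question}

\paragraph{Minor-free graphs.}
Borradaile, Le and Wulff-Nilsen~\cite{BLW17} proved that $K_r$-minor-free graphs have $(1+\eps)$-spanners of lightness $O(r\sqrt{\log r}\,\eps^{-3}\log(1/\eps))$. The best known bounds are $O((r\sqrt{\log r}/\eps+1/\eps^2)\log(1/\eps))$ and $\Omega(r/\eps+1/\eps^2)$, both from \cite{LS23}. They do not meet even for treewidth $4$. Later work~\cite{BHT25} concerns larger stretch.

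\begin{question}\label{q2}
What is the optimal lightness of $(1+\eps)$-spanners in graphs of bounded treewidth, and in minor-free graphs?
\end{question}

\paragraph{Euclidean Steiner spanners.}
A \emph{Steiner} spanner of a finite set $P\subset\R^d$ may use additional points of $\R^d$ as vertices. Its stretch is measured on pairs from $P$, and its weight is compared with the MST of $P$. Bhore and T\'oth~\cite{BT22} proved that lightness $\Omega(\eps^{-d/2})$ is necessary for each fixed $d\ge2$, and they attained this bound in the plane. For $d\ge3$ the best upper bound is $\tilde O(\eps^{-(d+1)/2})$, again from \cite{LS23}. The gap is recorded as open in \cite{BKMTWW26,FKT26}.

\begin{question}\label{q3}
Is lightness $O(\eps^{-d/2})$ achievable with Steiner points in every fixed dimension?
\end{question}

\subsection{Our Contribution}

Throughout, $0<\eps\le1/2$ and logarithms are to base $2$. For $\chi\ge2$ put
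\[\Lambda(\chi,\eps)=\Big(\frac\chi\eps+\frac1{\eps^2}\Big)\log\min\Big\{\chi,\frac1\eps\Big\}.\]
Our main result, Theorem~\ref{thm:main} below, says that the answer to Question~\ref{q1} is $\Theta(\Lambda(\chi,\eps))$. Thus the logarithm disappears for bounded $\chi$, but in general it multiplies both terms. We first state the applications.

\begin{theorem}\label{thm:tw}
Let $k\ge4$. The greedy $(1+\eps)$-spanner of a graph of treewidth at most $k$ has lightness $O(\Lambda(k,\eps))$. For some such graph, every $(1+\eps)$-spanner has lightness $\Omega(\Lambda(k,\eps))$.
\end{theorem}

\begin{theorem}\label{thm:minor}
Let $r\ge6$ and $\ell=\log\min\{r,1/\eps\}$. The greedy $(1+\eps)$-spanner of a $K_r$-minor-free graph has lightness
\[O\Big(\frac{r\sqrt{\log r}}{\eps}\,\ell+\frac{\ell}{\eps^2}\Big).\]
For some such graph, every $(1+\eps)$-spanner has lightness
\[\Omega\Big(\frac{r\sqrt{\log r}}{\eps}\Big(1+\frac{\ell}{\log\log r}\Big)+\frac{\ell}{\eps^2}\Big).\]
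\end{theorem}

When $r\sqrt{\log r}\le1/\eps$, both bounds are $\Theta(\eps^{-2}\log r)$. For larger $r$ they differ by a factor $O(\log\log r)$, which we have not been able to remove. Apart from this factor, Question~\ref{q2} is settled. The next theorem answers Question~\ref{q3}.

\begin{theorem}\label{thm:steiner}
Fix $d\ge3$. Every finite set in $\R^d$ has a Steiner $(1+\eps)$-spanner of lightness $O(\eps^{-d/2})$.
\end{theorem}

All our spanners can be built in polynomial time. We do not improve the near-linear running times in \cite{LS23}.

\subsection{The Transformation: Technical Highlights}

The \emph{stretch} of an edge $xy$ in a graph $Z$ is $d_Z(x,y)/w(xy)$. We use the oracle of \cite{LS23}, with its stretch written as $1+\sigma\eps$.

\begin{definition}[Sparse spanner oracle]\label{def:sso}
An oracle for $G$ of \emph{sparsity} $\chi$ and \emph{stretch} $1+\sigma\eps$ is a polynomial-time algorithm whose input consists of:
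\begin{enumerate}
\item a number $L>0$ and a spanning subgraph $Z$ of $G$, in which all edges of $G$ lighter than $L$ have stretch at most $(1+\eps)(1+\sigma\eps)$;
\item $p$ disjoint vertex sets, called \emph{clusters}, each inducing a subgraph of $Z$ of diameter at most $\eps L$;
\item a set $\mathcal E$ of edges of $G$ with weights in $[L,2L)$, each joining two different clusters and no two joining the same pair.
\end{enumerate}
It returns $E'\subseteq E(G)$ with $w(E')\le\chi pL$ such that every edge of $\mathcal E$ has stretch at most $1+\sigma\eps$ in $Z\cup E'$.
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
Let $\chi\ge2$ and $0\le\sigma\le1/\eps$. Given an oracle for $G$ of sparsity $\chi$ and stretch $1+\sigma\eps$, one can construct in polynomial time a $(1+\eps)(1+\sigma\eps)$-spanner of $G$ of lightness $O(\Lambda(\chi,\eps))$.

Conversely, for all $\chi\ge8$ and all $\eps$, some graph has an oracle of sparsity $\chi$ and stretch $1$, while all its $(1+\eps)$-spanners have lightness $\Omega(\Lambda(\chi,\eps))$.
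\end{theorem}

For oracles of stretch $t\ge2$, Le and Solomon obtain lightness $O(\chi\eps^{-1}\log(1/\eps))$. Proposition~\ref{prop:large} shows that this bound is already optimal.

Our upper bounds use two potentials, neither of which needs a hierarchy of clusters. The first is the Hausdorff content of the MST, and it pays for regions that contain much of the tree. The second is the largest weight of a Steiner tree on a vertex set, after subtracting a penalty for each vertex of the set. It pays for all other regions. To pay for up to $K$ edges per cluster, we compare two penalties that differ by a factor $O(K)$, so only $O(\log K)$ scales are charged to the same drop in potential.

Two ideas here come from earlier work. Gottlieb~\cite{Got15} treats regions with a heavy spanning tree separately. The principle that many spanner edges along a path force a proportionally large drop in potential is from \cite{LS19,LS23}.

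For Steiner spanners we handle $O(\eps^{-(d-1)/2})$ directions separately, as in \cite{LS19,BT22}, and we route through trees modelled on Solomon's shallow-light trees~\cite{Sol15}; see also \cite{FKT26}. A linear rescaling for each direction is used in \cite{BKMTWW26} to bound the size of planar spanners. The new step is the bound on the total weight over all scales. It combines our two lemmas with the analyst's traveling salesman theorem, applied in a different norm for each direction and each level of the trees.

\section{Preliminaries}\label{sec:prelim}

Graphs are connected and have positive edge weights. We regard an edge as a segment whose length is its weight, so that distances and balls also make sense for interior points of edges. A set is \emph{$s$-separated} if its points are pairwise at distance at least $s$. An edge $e=xy$ of $G$ is \emph{forced} if $d_{G-e}(x,y)>(1+\eps)w(e)$. Forced edges belong to every $(1+\eps)$-spanner.

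The \emph{greedy spanner} $H$ of $G=(V,E,w)$ is built by scanning the edges in nondecreasing order of weight, and keeping an edge if its current stretch exceeds $1+\eps$. Thus every edge of $G$ has a path of stretch at most $1+\eps$ in $H$ made of edges no heavier than itself. Also, $H$ contains an MST $M$ of $G$~\cite{ADDJS93}. We write $W=w(M)$. In a cycle of $H$ the last edge added is a heaviest one, so the cycle weighs more than $2+\eps$ times any of its edges. Hence
\begin{equation}\label{eq:forced}
d_{H-e}(x,y)>(1+\eps)w(e)\qquad\text{for every edge $e=xy$ of $H$.}
\end{equation}

For $i\in\mathbb Z$ let $L_i=2^i$ and $\lambda_i=\eps L_i$. Let $E_i$ be the set of edges of $H$ outside $M$ with weight in $[L_i,2L_i)$. By \eqref{eq:forced}, $E_i$ is empty if $L_i>W$. Let $X_i=M\cup\bigcup_{j<i}E_j$, and let $d_i$ be the distance in $X_i$. A path of length less than $L_i$ between vertices of $H$ lies in $X_i$.

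The following two packing lemmas are proved in Sections~\ref{sec:crowded} and~\ref{sec:fans}.

\begin{lemma}[Crowded points]\label{lem:crowded}
Let $\Gamma$ be a connected union of finitely many curves of total length $|\Gamma|$ in a metric space. Let $A\ge1$, let $s_i=2^is_0$, and let $N_i\subseteq\Gamma$ be $s_i$-separated for each $i\in\mathbb Z$. Call a point of $N_i$ \emph{crowded} if at least $40A$ points of $N_i$ lie within distance $As_i$ of it. If $c_i$ is the number of crowded points of $N_i$, then
\[\sum_is_ic_i=O(|\Gamma|\log(2A)).\]
\end{lemma}

A \emph{fan} at scale $i$ is a nonempty set $F=\{x_1y_1,\dots,x_ny_n\}\subseteq E_i$ with $d_H(x_k,x_l)\le\lambda_i/4$ for all $k,l$. Its \emph{center} is $x_1$.

\begin{lemma}[Fans]\label{lem:fans}
Let $1\le K\le1/\eps$. For each $i$, let $\mathcal F_i$ be a family of fans at scale $i$, each with at most $K$ edges, whose centers are pairwise more than $14L_i$ apart in $H$. Then
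\[\sum_i\lambda_i\sum_{F\in\mathcal F_i}|F|=O(W\log(2K)).\]
\end{lemma}

For a cube $Q$ of side $l(Q)$, let $3Q$ be the concentric cube of side $3l(Q)$.

\begin{theorem}[Jones~\cite{Jon90}, Okikiolu~\cite{Oki92}]\label{thm:jones}
Let $\Gamma\subset\R^d$ be connected, of length $|\Gamma|$. Let $\beta(Q)\,l(Q)$ be the least radius of a cylinder around a line that contains $\Gamma\cap3Q$. Then $\sum_Q\beta(Q)^2\,l(Q)=O_d(|\Gamma|)$, where the sum is over all dyadic cubes.
\end{theorem}

\section{Lightness Lower Bounds}\label{sec:lower}

The lower bounds in Theorems~\ref{thm:tw} and~\ref{thm:minor} are sums of two terms, and it suffices to realize each term separately.

\subsection{The Term $1/\eps^2$}

Le and Solomon~\cite{LS23} constructed graphs of treewidth $4$ whose $(1+\eps)$-spanners have lightness $\Omega(\eps^{-2})$. We use their recursive substitution with a new gadget, whose distances are a concave function of position along a path.

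\begin{lemma}\label{lem:add}
Let $K=2^h$, where $h\ge1$ is an integer and $K\le1/(60\eps)$. There is a graph of treewidth at most $13K^2$ whose $(1+\eps)$-spanners have lightness $\Omega(h/\eps^2)$.
\end{lemma}

This gives the lower bound $\Omega(\eps^{-2}\log\min\{k,1/\eps\})$ for every treewidth $k\ge4$. Indeed, if $k\ge52$ and $\eps\le1/120$, take the largest admissible $K$ with $13K^2\le k$. Otherwise the logarithm is bounded and the graphs of \cite{LS23} suffice. Graphs of treewidth $r-2$ are $K_r$-minor-free, so we also obtain the term $\ell/\eps^2$ in Theorem~\ref{thm:minor}.

\begin{proof}[Proof of Lemma~\ref{lem:add}]
\emph{The gadget.} Put $b=\lfloor1/(3K\eps)\rfloor\ge20$, $n=4K^2b$ and $\theta=1/(bh)$. Define
\[f(z)=z\quad(0\le z\le b),\qquad f(z)=z\big(1-\theta\log(z/b)\big)\quad(b\le z\le n).\]
Since $\log(n/b)\le4h$, the function $f$ is concave, its slope lies in $[1/2,1]$, and $f(z)\ge(1-4/b)z$.

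The gadget is a path on $0,1,\dots,n$ with unit weights, together with \emph{chords}. For $0\le i<h$ and $K\le m<2K$, let $z=m2^ib$. Add a chord $(a,a+z)$ of weight $f(z)$ for every multiple $a$ of $2^i$ in $[0,n-z]$. We call $z$ its \emph{span}; path edges have span $1$. There are $hK$ chord spans. They are multiples of $b$ in $[Kb,n/4]$, and a span $z$ differs from every other span by at least $z/(2K)$. The chords of each span weigh at least $(n/2^{i+1})(z/2)\ge nKb/4$. So all the chords together weigh at least $nhK^2b/4$.

\emph{Chords are forced.} Take a chord of span $z=m2^ib$ and another path between its ends, and let $y$ be the largest span on this path. Since $\eps<1/(2Kb)$, it suffices to show that the path weighs at least $f(z)+z/(2Kb)$.
\begin{itemize}
\item If $y\le z/2$, each edge weighs at least $f(z/2)/(z/2)=f(z)/z+\theta$ per unit of span. So the path weighs at least $f(z)+\theta z$.
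\item If $z/2<y<z$, then $v=z-y$ satisfies $v\ge b$ and $z/(2K)\le v\le z/2$. By concavity the path weighs at least $f(y)+f(v)\ge f(z)+\theta v\log(z/v)$. The concave function $v\log(z/v)$ is at least $zh/(2K)$ at both ends of this range of $v$, hence throughout.
\item If $y=z$, the path uses a chord of the same span shifted by at least $2^i$. Its other edges have total span at least $2^{i+1}$, so they weigh at least $2^i\ge z/(2Kb)$.
\item If $y>z$, then $f(y)\ge f(z)+z/(4K)$.
\end{itemize}

\emph{Recursion.} Let $D\in[(1-4/b)n,n]$ be the distance between the \emph{terminals} $0$ and $n$ in the gadget. Let $G_0$ be a single path edge of weight $1$. Obtain $G_l$ from $G_{l-1}$ by replacing each path edge, of weight $\omega$ say, by a gadget scaled by $\omega/D$, with its terminals at the ends of the edge.

Substitution preserves the distances between old vertices, even after an old chord is deleted. So old chords stay forced. Assume inductively that every path edge of $G_{l-1}$ is a shortest path. A path that leaves a new gadget and returns to it then has length at least $\omega$, which is more than twice the weight of any edge of that gadget. Hence the new chords are forced, and the new path edges are shortest paths.

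For $l\le b$, the path edges of $G_l$ form a spanning path of weight $(n/D)^l$. This lies between $1$ and $(1-4/b)^{-b}=O(1)$. So each round adds chords of weight at least $hK^2b/4$, and every $(1+\eps)$-spanner of $G_b$ has lightness $\Omega(hK^2b^2)=\Omega(h/\eps^2)$.

\emph{Treewidth.} Let $V_c$ be the set of gadget vertices congruent to $c$ modulo $b$. Chords stay inside these classes, and both terminals lie in $V_0$. The bags $V_0\cup V_c\cup V_{c+1}$, for $0\le c<b$, form a path decomposition with bags of size at most $12K^2+3\le13K^2$. Substitution glues two graphs along a pair of vertices that lies in a bag of each, so it preserves this bound.
\end{proof}

\subsection{The Term $\chi/\eps$}

Choose integers $\rho\ge2$ and $J\ge1$ with $\rho^{J-1}<1/\eps$, and a multiple $q$ of $\rho^J$. Let $R$ be a $\rho$-partite graph with parts of size $q/\rho$ and with an edge between every two parts. Put $\omega_j=\rho^j/(2\eps)$ and $B=\lceil\omega_J\rceil$.

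Take a complete $\rho$-ary tree of height $J$. For each leaf, create a path with unit weights on the \emph{positions} $0,\dots,Bq$. For a node $v$ of height $j$ and an integer $0\le a<B$, let $\Pi(v,a)$ consist of the vertices on the paths below $v$ whose positions lie in $[aq,(a+1)q)$ and are divisible by $\rho^j$. This set has $q$ vertices. If $j\ge1$, the children of $v$ divide it into $\rho$ equal parts. Place a copy of $R$ on these parts, and give its edges weight $\omega_j$ and \emph{level} $j$. Call the resulting graph $G$.

\begin{lemma}\label{lem:mult}
Every $(1+\eps)$-spanner of $G$ has lightness at least $J|E(R)|/(4q\eps)$.
\end{lemma}

\begin{proof}
We show that every edge $xy$ of level $j$ is forced. Any other $x$--$y$ path uses an edge of level at least $j$. If it uses two such edges, or one of level above $j$, it weighs at least $2\omega_j$. Otherwise it consists of one edge $x'y'\ne xy$ of level $j$ and two subpaths. One of these subpaths joins distinct vertices whose positions are divisible by $\rho^j$. It therefore weighs at least $\min\{\rho^j,\omega_1\}>\rho^j/2=\eps\omega_j$, as needed.

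The edges of each level weigh $B\rho^J|E(R)|/(2\eps)$ in total. The MST weighs at most $\rho^J(Bq+\omega_J)\le2\rho^JBq$.
\end{proof}

The graph $G$ has the following tree decomposition. The bag of $(v,a)$ consists of $\Pi(v,a)$ and the vertices at position $(a+1)q$ on the paths below $v$. For each $a$, join the bags as in the $\rho$-ary tree, and join the root bags for consecutive values of $a$. Each bag has at most $q+\rho^J$ vertices.

\paragraph{Treewidth $k$.}
Take $\rho=2$ and let $R$ be complete bipartite. Let $q$ be the largest power of two with $2q\le k$, and let $J=\min\{\log q,\lceil\log(1/\eps)\rceil\}$. The treewidth is less than $k$, and Lemma~\ref{lem:mult} gives lightness $\Omega(k\eps^{-1}\log\min\{k,1/\eps\})$. This completes the lower bound in Theorem~\ref{thm:tw}.

\paragraph{No $K_r$ minor.}
For bounded $r$, the lower bound in Theorem~\ref{thm:minor} is just $\Omega(\eps^{-2})$, so let $r$ be large. Take $\rho=\lceil\log r\rceil$, and let $J$ be maximal subject to $\rho^{J-1}<1/\eps$ and $\rho^J\le\sqrt r$. Then $J=\Omega(1+\ell/\log\log r)$. Let $q$ be the largest multiple of $\rho^J$ that is at most $r\sqrt{\log r}/16$. Form $R$ by including each possible edge independently with probability $1/2$. With high probability $|E(R)|=\Omega(q^2)$ and every two parts are adjacent, so Lemma~\ref{lem:mult} gives the required lightness.

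Let $R^+$ be $R$ with each part made into a clique. The counting argument of \cite{BCE80} shows that, with high probability, $R^+$ has no $K_{\lceil r/2\rceil}$ minor. To see this, fix $\lceil r/2\rceil$ disjoint vertex sets. At least $r/4$ of them have size at most $4q/r\le\frac14\sqrt{\log r}$. The added cliques have at most $q^2/(2\rho)\le r^2/512$ edges, so at least $r^2/50$ pairs of these small sets are joined by no clique edge. Each such pair is nonadjacent with probability at least $r^{-1/16}$, independently. So all pairs are adjacent with probability at most $\exp(-r^{31/16}/50)$. There are at most $(r+1)^q=\exp(O(r\log^{3/2}r))$ choices of the sets, and a union bound applies.

The \emph{torso} of a bag is the graph it induces, with its intersection with each adjacent bag made into a clique. A graph is $K_r$-minor-free if all torsos of a tree decomposition are. From a torso, delete the vertices it shares with its parent bag; for a root bag, delete those at positions $aq$ and $(a+1)q$. At most $q/\rho+2\sqrt r\le r/2$ vertices are deleted. What remains is a forest or a subgraph of $R^+$. Hence $G$ is $K_r$-minor-free, which completes the lower bound in Theorem~\ref{thm:minor}.

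\subsection{Large Stretch}

The next proposition allows clusters of diameter $\beta\eps L$ for a constant $\beta\ge1$, as \cite{LS23} does.

\begin{proposition}\label{prop:large}
Let $t\ge2$, let $\chi\ge1$ be an integer, and let $\eps$ be small in terms of $\beta$. Some graph has an oracle of stretch $1$ and sparsity $O(\beta\chi)$, while all its $2t$-spanners have lightness $\Omega(\chi\eps^{-1}\log(1/\eps))$.
\end{proposition}

\begin{proof}
Let $J=\lfloor\frac12\log(1/\eps)\rfloor$ and $n=2^J\lceil1/\eps\rceil$. A \emph{color} is a triple $(j,a,c)$ with $1\le j\le J$, with $a\in[0,n)$ divisible by $2^j$, and with $1\le c\le\chi$. Take a connected regular bipartite graph whose degree is the number of colors and whose girth exceeds $2t2^J+1$~\cite{ES63}. Color its edges properly, using K\H{o}nig's theorem. Replace each vertex by a path with unit weights on $0,\dots,n-1$. Replace each edge of color $(j,a,c)$ by an edge of weight $2^j/\eps$ between the two vertices at position $a$.

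By the girth condition, every $2t$-spanner contains all the colored edges. They weigh $\chi nJ/(2\eps)$ per path, while the MST weighs at most $2n$ per path.

The oracle returns $\mathcal E$. If $\mathcal E$ consists of unit edges, the clusters are singletons and the sparsity is $O(1)$. Otherwise its edges have a common weight $2^j/\eps$. Each cluster is then a subpath of length at most $\beta2^j$, and meets at most $(\beta+1)\chi$ of these edges.
\end{proof}

\part{The Transformation: Applications}

\section{Bounded Treewidth and Minor-Free Graphs}\label{sec:minor}

As in \cite{LS23}, let the oracle return $\mathcal E$ itself, so that $\sigma=0$. The $p$ clusters and the edges of $\mathcal E$ form a simple minor of $G$. This minor has at most $kp$ edges if $G$ has treewidth at most $k$, and $O(r\sqrt{\log r}\,p)$ edges if $G$ is $K_r$-minor-free~\cite{Kos84,Tho84}. The sparsity is therefore $2k$ or $O(r\sqrt{\log r})$, respectively. With this oracle, the algorithm of Section~\ref{sec:main} outputs exactly the greedy spanner. The upper bounds in Theorems~\ref{thm:tw} and~\ref{thm:minor} follow.

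The same oracle, together with the lower bound in Theorem~\ref{thm:tw} for $k=\lfloor\chi/2\rfloor$, proves the converse part of Theorem~\ref{thm:main}.

\section{Steiner Euclidean Spanners: Proof of Theorem~\ref{thm:steiner}}\label{sec:steiner}

In this section constants may depend on $d$. We may assume that $\eps$ is small, and it suffices to achieve stretch $1+O(\eps)$. Let $H$ be the greedy spanner of the point set $P$, with the notation of Section~\ref{sec:prelim}. We regard $M$ as a union of segments in $\R^d$. Put
\[\eta=\sqrt\eps,\qquad J=\lceil\log_3(1/\eps)\rceil,\qquad\alpha_j=(3/2)^j\eta\quad(0\le j\le J).\]
Since $\log_3(3/2)<1/2$, we have $\eta\le\alpha_j\le1$.

\subsection{The Construction}

Let $U$ be a maximal set of unit vectors with pairwise angles at least $\eta$, so $|U|=O(\eta^{1-d})$. Orient each edge $pq$ of each $E_i$ arbitrarily, and assign it to some $u\in U$ within angle $\eta$ of $q-p$. Let $P_{i,u}$ be the set of endpoints of the edges of $E_i$ assigned to $u$.

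Fix $i$ and $u$, and write $L=L_i$. Use orthonormal coordinates $(x,t)\in\R^{d-1}\times\R$ with the $t$-axis along $u$. We call $x$ the \emph{lateral} part of a vector. For $0\le j\le J$, tile space by a grid of \emph{level-$j$ boxes}, with lateral sides and height
\[a_j=2^{-j}\eta L=\alpha_j3^{-j}L,\qquad b_j=3^{-j}L/100,\]
respectively. Anchor the grids at the origin, so that they are nested. A box is \emph{occupied} if it meets $P_{i,u}$. Let $n_j(i,u)$ be the number of occupied level-$j$ boxes. For such a box $Q$ with center $c$, create the Steiner points $Q^\pm=c\pm3b_ju$. Add the following segments.
\begin{enumerate}
\item For each occupied box $Q$ of level $j\ge1$ with parent $\hat Q$, add $Q^+\hat Q^+$ and $Q^-\hat Q^-$.
\item In each occupied box $Q$ of level $J$, choose a \emph{representative} from $P\cap Q$ and join it to $Q^+$ and $Q^-$.
\item For each edge $pq\in E_i$ assigned to $u$, join $Q_p^+$ to $Q_q^-$, where $Q_p$ and $Q_q$ are the level-$0$ boxes containing $p$ and $q$.
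\end{enumerate}
The spanner $Z$ consists of $M$ and these segments, for all $i$ and $u$.

A segment created for a level-$j$ box has length $O(b_j)$. In step 3, each level-$0$ box is joined to only $O(1)$ others, because $q-p$ has lateral part at most $2\eta L$ and length less than $2L$. Hence
\begin{equation}\label{eq:weight}
w(Z)\le W+O\Big(\sum_{u\in U}\sum_{j=0}^J\sum_i3^{-j}L_i\,n_j(i,u)\Big).
\end{equation}

\begin{lemma}
$Z$ is a Steiner $(1+O(\eps))$-spanner of $P$.
\end{lemma}

\begin{proof}
It suffices to show, by induction on $i$, that the edges of $X_i$ have stretch at most $1+C\eps$ in $Z$ for a suitable constant $C$. This holds for the edges of $M$. Let $pq\in E_i$ be assigned to $u$, and let $\hat p,\hat q$ be the representatives of the level-$J$ boxes of $p,q$. Walk from $\hat p$ through the points $Q^+$ of the boxes containing $p$, cross the segment of step 3, and continue through the points $Q^-$ of the boxes containing $q$ to $\hat q$.

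The first and last segments have length $O(\eps L)$. A segment that advances by $\tau>0$ along $u$ and has lateral part $\xi$ has length at most $\tau+\xi^2/(2\tau)$. A segment between levels $j$ and $j-1$ has $\tau\ge5b_j$ and $\xi=O(a_j)$, so its excess over $\tau$ is $O((3/4)^j\eps L)$. The segment of step 3 has $\tau\ge L/2$ and $\xi=O(\eta L)$, so its excess is $O(\eps L)$. The advances sum to at most $\|q-p\|$. Thus $d_Z(\hat p,\hat q)\le\|q-p\|+O(\eps L)$.

Finally, $d_H(p,\hat p)=O(\eps L)<L$, so this distance is attained in $X_i$. By induction $d_Z(p,\hat p)\le2d_H(p,\hat p)$ provided $C\eps\le1$, and likewise for $q$. None of the implied constants depends on $C$, so the induction closes.
\end{proof}

\subsection{The Weight}

For $u\in U$ and $0\le j\le J$, define the norm
\[\|(x,t)\|_j=\big(\|x\|^2/\alpha_j^2+t^2\big)^{1/2}.\]
It becomes the Euclidean norm after a linear change of coordinates. In this norm $M$ has length at most $W/\alpha_j$, and the sides of a level-$j$ box are $\Theta(3^{-j}L_i)$. Let $m_j(i,u)$ be the largest size of a subset of $P_{i,u}$ that is $L_i$-separated in $\|\cdot\|_j$, and put
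\[\mu_j=\sum_{u\in U}\sum_iL_i\,m_j(i,u).\]
The norms decrease with $j$, so $\mu_j$ is nonincreasing in $j$.

Fix $u$ and $j$. Apply Lemma~\ref{lem:crowded} to $M$ in the norm $\|\cdot\|_j$, with $s_i=3^{-j}L_i$ and $A=3^j$, and with $N_i$ a maximal $s_i$-separated subset of $P_{i,u}$. We have $n_j(i,u)=O(|N_i|)$. At most $40\cdot3^jm_j(i,u)$ points of $N_i$ are uncrowded, since they all lie within distance $L_i$ of a maximal $L_i$-separated set of uncrowded points. Therefore
\[\sum_i3^{-j}L_i\,n_j(i,u)=O\Big(\frac{(j+1)W}{\alpha_j}+\sum_iL_i\,m_j(i,u)\Big).\]
Since $|U|/\alpha_j=O((2/3)^j\eta^{-d})$, substituting in \eqref{eq:weight} gives
\begin{equation}\label{eq:weight2}
w(Z)=O\Big(\eta^{-d}W+\sum_{j=0}^J\mu_j\Big).
\end{equation}

To bound $\mu_j$, we first show that little of $M$ lies near the greedy edges of each scale. Let $Y_i^*$ be a maximal subset of $M$ that is $\eta L_i$-separated in the Euclidean norm. Let $Y_i$ consist of its points within Euclidean distance $L_i$ of an endpoint of an edge of $E_i$.

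\begin{lemma}\label{lem:near}
$\sum_i\eta L_i|Y_i|=O(W/\eps)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:crowded} to the sets $Y_i$, with $s_i=\eta L_i$ and $A=16/\eta$. The crowded points contribute $O(W\log(1/\eps))$. Among the uncrowded points of $Y_i$, take a maximal subset with pairwise distances greater than $16L_i$. Each of its points accounts for $O(1/\eta)$ uncrowded points, and lies within distance $L_i$ of the center of a fan with one edge. These fans form a family $\mathcal F_i$ whose centers are more than $14L_i$ apart, in $\R^d$ and hence in $H$. So the uncrowded points contribute $O(\sum_iL_i|\mathcal F_i|)$. This is $O(W/\eps)$ by Lemma~\ref{lem:fans} with $K=1$.
\end{proof}

\begin{lemma}\label{lem:mu}
$\mu_j=O\big((2/3)^j\eta^{-d}+(3/2)^{j(d-1)}\eps^{-1}\big)\,W$.
\end{lemma}

\begin{proof}
For each $i$ and $u$, fix a set attaining $m_j(i,u)$, and write $L=L_i$. Call a point $p$ of this set \emph{flat} if, in the norm $\|\cdot\|_j$, the part of $M$ within distance $4L$ of $p$ lies within distance $L/100$ of a line.

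\emph{Non-flat points.} Fix $u$, and use coordinates in which $\|\cdot\|_j$ is Euclidean. A non-flat point lies in a dyadic cube $Q$ of side $4L$ with $\beta(Q)\ge1/400$. Each such cube contains $O(1)$ points of an $L$-separated set. By Theorem~\ref{thm:jones}, the non-flat points contribute $O(W/\alpha_j)$ to $\mu_j$ for each $u$. Summing over $u$ gives the first term.

\emph{Flat points.} Fix $i$ with $E_i\ne\emptyset$, so that $M$ has diameter at least $L$. For each $y\in M$, fix a path $\gamma_y$ in $M$ that starts at $y$ and stops when it first reaches Euclidean distance $L/4$ from $y$. Let $z_y$ be its last point. These choices do not depend on $u$.

Let $p$ be flat for $u$, and let $q$ be the other endpoint of an edge that puts $p$ in $P_{i,u}$. Then $|t(q)-t(p)|\ge0.9L$ and $\|x(q)-x(p)\|/\alpha_j\le2L$, and so $\|q-p\|_j\le3L$. Both points are therefore close to the line in the definition of flatness, which bounds its slope by $2.3$. It follows that any two points $y,z\in M$ within $\|\cdot\|_j$-distance $4L$ of $p$ satisfy
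\[\|x(z)-x(y)\|/\alpha_j\le3\,|t(z)-t(y)|+L/10.\]
Suppose that $y\in M$ and $\|y-p\|_j\le2L$. Along $\gamma_y$ the coordinate $t$ stays within $L/4$ of $t(y)$. So, as long as $\gamma_y$ is within $\|\cdot\|_j$-distance $4L$ of $p$, it is within distance $L$ of $y$, and hence within $3L$ of $p$. By continuity,
\begin{equation}\label{eq:stay}
\|z-y\|_j\le L\qquad\text{for all }z\in\gamma_y.
\end{equation}
In particular $z_y-y$, which has Euclidean length $L/4$, has lateral part at most $\alpha_jL$. So it makes an angle $O(\alpha_j)$ with $u$ or $-u$.

Charge the pair $(p,u)$ to every point $y\in Y_i^*$ within Euclidean distance $\eta L$ of $\gamma_p$. There are at least $1/(8\eta)$ such points, and all of them lie in $Y_i$. By \eqref{eq:stay} applied to $p$, each satisfies $\|y-p\|_j\le L+\eta L/\alpha_j\le2L$. A given $y$ is therefore charged only for directions $u$ within angle $O(\alpha_j)$ of $\pm(z_y-y)$. There are $O((\alpha_j/\eta)^{d-1})$ such directions, and for each of them $y$ is charged by $O(1)$ points $p$. So the number of flat pairs at scale $i$ is $O((3/2)^{j(d-1)}\eta|Y_i|)$. Lemma~\ref{lem:near} now gives the second term.
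\end{proof}

Let $j_0\le J$ be the least integer with $(3/2)^{j_0}\ge J$. By monotonicity and Lemma~\ref{lem:mu},
\[\sum_{j=0}^J\mu_j\le\sum_{j=0}^{j_0}\mu_j+J\mu_{j_0}=O\big(\eta^{-d}+J^d/\eps\big)\,W.\]
As $J=O(\log(1/\eps))$ and $d\ge3$, this is $O(\eps^{-d/2}W)$. Together with \eqref{eq:weight2}, this proves Theorem~\ref{thm:steiner}.

\part{The Transformation: The Proof}

\section{From Packing to Lightness: Proof of Theorem~\ref{thm:main}}\label{sec:main}

The converse part was proved in Section~\ref{sec:minor}. Here we prove the upper bound.

\paragraph{Construction.}
Compute the greedy spanner $H$ and set $Z=M$. Process the nonempty sets $E_i$ in increasing order of $i$. We maintain the invariant that, before round $i$, every edge of $X_i$ has stretch at most $1+\sigma\eps\le2$ in $Z$. Every edge of $G$ lighter than $L_i$ then has stretch at most $(1+\eps)(1+\sigma\eps)$ in $Z$.

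In round $i$, choose a maximal set $N_i\subseteq V$ that is $\lambda_i/16$-separated in $Z$. Grow a shortest-path forest in $Z$ from $N_i$, and let its trees be the clusters. Each cluster has radius at most $\lambda_i/16$ in $Z$. Since $d_H\le2d_G\le2d_Z$, each vertex is within distance $\lambda_i/8$ of its root in $H$. By the invariant, $N_i$ is $\lambda_i/32$-separated in $H$.

Two vertices of one cluster are joined in $X_i$ by a path of length at most $\lambda_i/4$. So by \eqref{eq:forced}, no edge of $E_i$ has both ends in one cluster. Likewise no two edges of $E_i$ join the same pair of clusters, as the heavier one would have a detour only $\lambda_i/2$ longer than itself.

For $u\in N_i$, let $\deg_i(u)$ be the number of edges of $E_i$ that meet the cluster of $u$. Call the cluster \emph{heavy} if $\deg_i(u)\ge\chi$. Run the oracle on the heavy clusters and the edges of $E_i$ between them. Add its output to $Z$, and also add all other edges of $E_i$. This restores the invariant, so the final $Z$ has the stated stretch. Moreover,
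\begin{equation}\label{eq:cost}
w(Z)\le W+2\sum_iL_i\sum_{u\in N_i}\min\{\deg_i(u),\chi\}.
\end{equation}

\paragraph{Crowded clusters.}
Apply Lemma~\ref{lem:crowded} to $M$ in the metric $d_H$, with $s_i=\lambda_i/32$ and $A=480/\eps$, so that $As_i=15L_i$. The crowded points contribute $O(\chi\eps^{-1}\log(1/\eps))W$ to \eqref{eq:cost}. This is $O(\Lambda(\chi,\eps))W$. Indeed, if $\chi\ge\eps^{-1/2}$ then $\log(1/\eps)\le2\log\min\{\chi,1/\eps\}$, and otherwise $\chi\eps^{-1}\log(1/\eps)=O(\eps^{-2})$.

\paragraph{Uncrowded clusters.}
Put $K=\lfloor\min\{\chi,1/\eps\}\rfloor\ge2$ and $k_i(u)=\min\{\deg_i(u),K\}$. Among the uncrowded points with $k_i(u)\ge1$, repeatedly select one with the largest value of $k_i$, and discard all points within distance $15L_i$ of it in $H$. Each selection discards $O(1/\eps)$ points.

For each selected $u$, form a fan from $k_i(u)$ edges that meet its cluster. The centers of these fans are more than $15L_i-\lambda_i/4>14L_i$ apart. By Lemma~\ref{lem:fans},
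\[\sum_iL_i\sum_{u\text{ uncrowded}}k_i(u)=O(\eps^{-2})\sum_i\lambda_i\sum_{u\text{ selected}}k_i(u)=O(\eps^{-2}W\log K).\]
Finally, $\min\{\deg_i(u),\chi\}\le(\chi/K)\,k_i(u)$ and $\chi/K=O(1+\chi\eps)$. So the uncrowded points also contribute $O(\Lambda(\chi,\eps))W$ to \eqref{eq:cost}. This proves Theorem~\ref{thm:main}.

\section{Crowded Points: Proof of Lemma~\ref{lem:crowded}}\label{sec:crowded}

Let $h(\delta)$ be the infimum of $\sum_k\operatorname{diam}(U_k)$ over finite covers of $\Gamma$ by sets $U_k$ of diameter at most $\delta$. This is the Hausdorff content at scale $\delta$. It is nonincreasing in $\delta$ and lies in $[0,|\Gamma|]$. Fix $i$ and write $s=s_i$. We show that
\begin{equation}\label{eq:content}
s\,c_i\le8\big(h(s/4)-h(5As)\big).
\end{equation}
Summing over $i$ then proves the lemma, because the right side telescopes with overlap $\lceil\log(20A)\rceil$.

Assume $c_i>0$. Choose a maximal set $C$ of crowded points with pairwise distances greater than $2As$. Assign each point of $N_i$ within distance $2As$ of $C$ to a nearest point of $C$. Every crowded point is assigned. Each $z\in C$ receives all points of $N_i$ within distance $As$ of it, so it receives $n_z\ge40A$ points.

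Take a cover of $\Gamma$ by sets of diameter at most $s/4$. For an assigned point $y$, the sets that meet the ball $B(y,s/4)$ have total diameter at least $s/4$. This is because $\Gamma$ is connected and leaves the ball, so the distance from $y$, a $1$-Lipschitz function, takes every value in $[0,s/4]$ on $\Gamma$. No set of the cover meets two of these balls.

For each $z\in C$, replace all sets that meet the balls of the points assigned to $z$ by their union. The union has diameter at most $5As$, and the replacement saves at least $n_zs/4-5As\ge n_zs/8$. Since $\sum_zn_z\ge c_i$, this proves \eqref{eq:content}.

\section{Fans: Proof of Lemma~\ref{lem:fans}}\label{sec:fans}

\subsection{The Potential Function}

For nonempty $S\subseteq V$, let $\St_i(S)$ be the least weight of a subtree of $X_i$ that contains $S$. For $\mu>0$ define
\[\Psi_i(\mu)=\max_{\emptyset\ne S\subseteq V}\big(\St_i(S)-\mu|S|\big).\]
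This is nonincreasing in both $i$ and $\mu$, and $-\mu\le\Psi_i(\mu)\le W$. Write $f_i=\sum_{F\in\mathcal F_i}|F|$.

\begin{lemma}\label{lem:drop}
$\lambda_if_i\le16\big(\Psi_i(\lambda_i/32)-\Psi_{i+1}(K\lambda_i)\big)$.
\end{lemma}

Lemma~\ref{lem:fans} follows. Put $\psi_i=\Psi_i(\lambda_i/32)$ and $m=\lceil\log(32K)\rceil$. By monotonicity, $\lambda_if_i\le16(\psi_i-\psi_{i+m})$. Only finitely many $f_i$ are nonzero, and only indices with $L_i\le W$ matter. For these indices, $\psi_{i+m}\ge-2K\lambda_i\ge-2W$. The sum therefore telescopes to at most $48mW$.

\subsection{A Fan Is a Shortcut}

Fix $i$, and write $L=L_i$ and $\lambda=\lambda_i$. The \emph{terminals} of a fan $F=\{x_1y_1,\dots,x_ny_n\}$ are its center $x=x_1$ and the points $y_1,\dots,y_n$. Put $w_k=w(x_ky_k)$. Since $d_i(x_k,x_l)\le\lambda/4$ for all $k,l$, we have
\begin{equation}\label{eq:short}
d_{i+1}(x,y_k)\le w_k+\lambda/4\le3L.
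\end{equation}

\begin{claim}\label{clm:walk}
A walk in $X_i$ from $a$ to $b$ that visits all terminals of $F$ has length at least $d_{i+1}(a,b)+|F|\lambda/4$.
\end{claim}

\begin{proof}
Apply \eqref{eq:forced} to the edge $x_ky_k$, once with the detour through $x$ and once with the detour through another edge $x_ly_l$. This gives
\[d_i(x,y_k)>w_k+3\lambda/4,\qquad d_i(y_l,y_k)>w_k-w_l+3\lambda/4\quad(l\ne k).\]
On one side of a visit to $x$, the walk visits $n'\ge|F|/2$ of the points $y_k$. List them in the order in which they are first met when moving away from $x$, and let $y_k$ be the last. Adding the inequalities along this list shows that the subwalk between $x$ and $y_k$ has length more than $w_k+3n'\lambda/4$. By \eqref{eq:short}, replacing it by a shortest path in $X_{i+1}$ saves at least $n'\lambda/2\ge|F|\lambda/4$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:drop}}

Let $S$ attain $\Psi_{i+1}(K\lambda)$. Let $Q$ be the set of terminals of all fans in $\mathcal F_i$, so $|Q|\le2f_i$. Let $T$ be a minimum-weight subtree of $X_i$ containing $S\cup Q$. By the definition of $\Psi_i$,
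\begin{equation}\label{eq:T}
w(T)\le\Psi_i(\lambda/32)+\frac{\lambda}{32}\big(|S|+2f_i\big).
\end{equation}
Let $T_0$ be the minimal subtree of $T$ containing $S$. A point is \emph{special} if it lies in $S$ or has degree at least three in $T_0$. All leaves of $T_0$ lie in $S$, so there are at most $2|S|$ special points.

For $F\in\mathcal F_i$, let $B_F$ be the closed ball of radius $7L$ in $H$ around its center. These balls are pairwise disjoint. Call $F$ \emph{free} if $B_F$ contains no special point. At most $2|S|$ fans are not free, so
\begin{equation}\label{eq:free}
\sum_{F\text{ free}}|F|\ge f_i-2K|S|.
\end{equation}
Let $h_F$ be the length of $(T\setminus T_0)\cap B_F$.

Starting from $T_0$, we modify a connected network containing $S$, one free fan at a time. A modification for $F$ deletes an open arc of $T_0$ inside $B_F$ and adds a \emph{link} between two points of $B_F$. A link is an abstract edge, attached only at its ends, whose length is their distance in $X_{i+1}$. So the part of $T_0$ in $B_F$ is still untouched when $F$ is processed. We arrange that the length of the network drops by some $g_F\ge0$ with
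\begin{equation}\label{eq:gain}
g_F+h_F\ge|F|\lambda/8.
\end{equation}

Note that $|F|\lambda\le K\eps L\le L$. If $h_F\ge L$, we do nothing. Otherwise, for a terminal $q$ of $F$, let $\pi(q)$ be the point where the path of $T$ from $q$ first meets $T_0$. This path has length less than $L$, since otherwise its first $L$ units would lie in $B_F$ and give $h_F\ge L$. So it lies within distance $4L$ of the center $x$. As $F$ is free, every point of $T_0\cap B_F$ has degree two in $T_0$. Hence each component of $T_0\cap B_F$ is an arc whose ends are at distance exactly $7L$ from $x$.

\paragraph{Case 1: all the points $\pi(q)$ lie in one component.}
Let $I$ be the minimal subarc containing them, with ends $a$ and $b$. Replace $I$ by a link from $a$ to $b$, so that $g_F=|I|-d_{i+1}(a,b)\ge0$. The network stays connected. Following $I$, and going around the subtrees that lead from $I$ to terminals, gives a walk in $X_i$ from $a$ to $b$. It visits all terminals and has length at most $|I|+2h_F$. By Claim~\ref{clm:walk}, $g_F+2h_F\ge|F|\lambda/4$, which implies \eqref{eq:gain}.

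\paragraph{Case 2: $a=\pi(x)$ and some $b=\pi(y_k)$ lie in different components.}
By \eqref{eq:short}, $d_{i+1}(a,b)\le L+3L+L=5L$. The current network contains a simple path from $a$ to $b$. This path begins by following the component of $a$ to one of its ends. That initial arc has length at least $6L$, because $a$ is within distance $L$ of $x$. Add a link from $a$ to $b$. The arc now lies on a cycle, and we delete its interior. The network stays connected and $g_F\ge L$, so \eqref{eq:gain} holds.

\medskip
Once all free fans are processed, replace each link by a shortest path in $X_{i+1}$. The result is a connected subset of $X_{i+1}$ containing $S$. Since $w(T_0)\le w(T)-\sum_Fh_F$, inequalities \eqref{eq:gain} and \eqref{eq:free} give
\[\St_{i+1}(S)\le w(T)-\frac\lambda8\big(f_i-2K|S|\big).\]
Combining this with \eqref{eq:T},
\begin{align*}
\Psi_{i+1}(K\lambda)&=\St_{i+1}(S)-K\lambda|S|\\
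&\le\Psi_i(\lambda/32)-\frac{\lambda f_i}{16}+\lambda|S|\Big(\frac1{32}+\frac K4-K\Big)\le\Psi_i(\lambda/32)-\frac{\lambda f_i}{16}.
\end{align*}
This proves Lemma~\ref{lem:drop}, and with it Lemma~\ref{lem:fans}.

\end{document}
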